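\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tr}[1]{{}^{t}#1}
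\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Surf}{Surf}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title[Integral motives of Hilbert schemes]{Integral Chow motives of Hilbert schemes of points on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C05, 14C15, 14C25}

\begin{document}

\begin{abstract}
Over any field, we show that the integral Chow motive of a smooth projective surface $X$ determines the integral Chow motive of the Hilbert scheme $X^{[n]}$ for every $n$. This answers a question of Totaro. More precisely, we extend $X\mapsto X^{[n]}$ to functors on direct summands of motives of surfaces, which together turn direct sums into tensor products. We deduce an integral product formula of G\"ottsche type, and a bound on the torsion in the Chow groups of Hilbert schemes of Enriques surfaces.
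\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%

Let $k$ be a field and let $X$ be a smooth projective surface over $k$, possibly disconnected. The Hilbert scheme $X^{[n]}$ of subschemes of length $n$ is smooth and projective of dimension $2n$, and the Hilbert--Chow morphism
\[\rho\colon X^{[n]}\to S^nX\]
resolves the singularities of the symmetric product \cite{Fog}.

For a commutative ring $R$, let $\Chow(k,R)$ be the category of Chow motives with coefficients in $R$. We use the covariant convention
\[\Hom(M(V)_R,M(W)_R)=\CH_{\dim V}(V\times W)\otimes R,\]
write $\LL$ for the Lefschetz motive, and drop $R$ when $R=\Z$. For a partition $\nu$ with $\ell=\ell(\nu)$ parts, let $A_\nu\subset\fS_\ell$ be the group permuting equal parts.

With rational coefficients, the motive of $X^{[n]}$ was computed by de Cataldo and Migliorini.

\begin{theorem*}[{\cite[Theorem 6.2.1]{dCM}}]
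There is an isomorphism
\[M(X^{[n]})_\Q\cong\bigoplus_{\nu\vdash n}\bigl(M(X)_\Q^{\otimes\ell(\nu)}\bigr)^{A_\nu}\otimes\LL^{n-\ell(\nu)}.\]
\end{theorem*}

This decomposition uses denominators and gives no information about torsion. Over the integers, Totaro proved that if $M(X)$ is a direct sum of powers of $\LL$, then so is $M(X^{[n]})$ \cite[Theorem 4.1]{Tot}. (His theorem allows coefficients in any principal ideal domain of characteristic zero.) In the introduction of the same paper he asked whether $M(X^{[n]})$ is determined by $M(X)$ for an arbitrary surface. We prove that it is.

Recall that a commutative ring $R$ is \emph{binomial} if it is torsion-free and $\binom rj\in R\otimes\Q$ lies in $R$ for all $r\in R$ and $j\ge 0$. Examples are $\Z$, all subrings of $\Q$, and $\Z_p$.

\begin{theorem}\label{thm:determined}
Let $X$ and $Y$ be smooth projective surfaces over a field $k$. If $M(X)\cong M(Y)$, then
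\[M(X^{[n]})\cong M(Y^{[n]})\qquad\text{for all }n\geq 0.\]
The same implication holds with coefficients in any binomial ring, and with coefficients in $\Z/m$ for any $m\geq 2$.
\end{theorem}

The isomorphism comes from a functor. Let $\Surf(k,R)\subset\Chow(k,R)$ be the full subcategory of motives $(X,e)$, where $X$ is a smooth projective surface and $e$ is an idempotent endomorphism of $M(X)_R$. It is closed under direct sums, because surfaces may be disconnected.

\begin{theorem}\label{thm:functor}
Let $R$ be a binomial ring. There are (non-additive) functors
\[F_n\colon\Surf(k,R)\to\Chow(k,R),\qquad n\ge0,\]
such that $F_n(M(X)_R)=M(X^{[n]})_R$, with the following properties.
\begin{enumerate}
\item $F_0$ is constant with value $\one$, and $F_1$ is the inclusion.
\item There are natural isomorphisms
\[F_n(M\oplus M')\cong\bigoplus_{a+b=n}F_a(M)\otimes F_b(M').\]
\item The $F_n$ commute with extensions of $k$ and with homomorphisms of binomial rings.
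\item For $R=\Q$ we have $F_n(M)\cong\bigoplus_{\nu\vdash n}(M^{\otimes\ell(\nu)})^{A_\nu}\otimes\LL^{n-\ell(\nu)}$.
\end{enumerate}
\end{theorem}

We make a few comments on the scope of these statements.
\begin{enumerate}
\item The isomorphism $M(X)\cong M(Y)$ need not respect intersection products, Poincar\'e duality or canonical classes. The field may be imperfect, and its characteristic is not inverted.
\item There are many pairs of surfaces with isomorphic motives that are not sums of powers of $\LL$. For instance, non-isomorphic complex curves $C,C'$ can have isomorphic unpolarized Jacobians \cite{How}. Then $M(C)\cong M(C')$, and Theorem~\ref{thm:determined} applies to $C\times D$ and $C'\times D$ for any smooth projective curve $D$.
\item The case $R=\Z/2$ contrasts with cohomology. As recalled in \cite{Tot}, the graded vector space $H^*(X,\F_2)$ does not determine $H^*(X^{[2]},\F_2)$.
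\end{enumerate}

Theorem~\ref{thm:functor} turns any decomposition of $M(X)$ into a decomposition of $M(X^{[n]})$. In particular it gives an integral, motivic version of G\"ottsche's product formula \cite{Got}.

\begin{corollary}\label{cor:product}
Suppose that $M(X)\cong\one^{\oplus r_0}\oplus\LL^{\oplus r_1}\oplus(\LL^2)^{\oplus r_2}\oplus M'$. Then $M(X^{[n]})$ is isomorphic to the coefficient of $q^n$ in
\[\prod_{j\ge1}\prod_{i=0}^2\bigl(1-\LL^{i+j-1}q^j\bigr)^{-r_i}\cdot\sum_{b\ge0}F_b(M')\,q^b,\]
where, after expansion, sums and products are read as $\oplus$ and $\otimes$.
\end{corollary}

We also bound the order of $F_n$ on torsion morphisms (Theorem~\ref{thm:torsion}), with the following consequence.

\begin{corollary}\label{cor:torsion}
Let $X$ be a connected smooth complex projective surface with $p_g=q=0$ and $\CH_0(X)=\Z$. Let $N$ be the exponent of $\Pic(X)_{\mathrm{tors}}$. For $n\ge1$, the motive $M(X^{[n]})$ is a direct sum of powers of $\LL$ and of a motive whose identity is killed by
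\[N\prod_{p\mid N}p^{\lfloor\log_pn\rfloor}.\]
In particular, if $X$ is an Enriques surface, then $2^{1+\lfloor\log_2n\rfloor}$ kills the torsion of $\CH^*(X^{[n]}_K)$ for every field extension $K/\C$.
\end{corollary}

\subsection{Structure of the proof}
The task is to attach to each class $f\in\CH_2(X\times Y)$ a class in $\CH_{2n}(X^{[n]}\times Y^{[n]})$, compatibly with composition. With rational coefficients there is a formula. If $\Gamma_\nu$ is the incidence correspondence from $X^{\ell(\nu)}$ to $X^{[n]}$ used in \cite{dCM}, one takes
\begin{equation}\label{eq:intro}
F_n(f)=\sum_{\nu\vdash n}\frac{(-1)^{n-\ell(\nu)}}{|A_\nu|\prod_i\nu_i}\;\Gamma^Y_\nu\circ f^{\times\ell(\nu)}\circ\tr{\Gamma}^X_\nu.
\end{equation}
In an integral Chow group the division need not be possible, and when it is possible it need not be unique. We therefore perform it on cycles, before passing to rational equivalence.

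\subsubsection{Bifinite cycles}
Call a $2$-cycle on $X\times Y$ \emph{bifinite} if its support is finite over both $X$ and $Y$. For such a cycle, the semismallness of $\rho$ confines all terms of \eqref{eq:intro} to a closed set of dimension at most $2n$. The group $\CH_{2n}$ of that set is free abelian. Thus $F_n(f)$ is a well-defined cycle with rational coefficients, and the rational computation of $F_n(g)\circ F_n(f)$ becomes an equality of cycles.

\subsubsection{Integrality}
The central step is the following special case of Theorem~\ref{thm:integral}.

\begin{theorem}
If $f$ is a bifinite cycle with integer coefficients, then the cycle $F_n(f)$ has integer coefficients.
\end{theorem}

When $f$ is reduced and generically \'etale over both factors, it looks \'etale locally like the diagonal, and $F_n$ of the diagonal is the diagonal. Near its generic points, any effective $f$ is a limit of such cycles. The remaining case follows because $F_n$ is polynomial.

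\subsubsection{Rational equivalence}
Integrality also holds in families, so $F_n$ takes rational equivalences through bifinite cycles to integral rational equivalences. The moving lemma of Friedlander and Lawson \cite{FL,FV} shows that bifinite cycles modulo such equivalences form exactly the group $\CH_2(X\times Y)$.

\begin{remark}
The correspondences $\Gamma_\nu$ go back to the work of Nakajima \cite{Nak} and Grojnowski \cite{Gro}. Integral combinations of their operators on cohomology modulo torsion were studied by Qin--Wang \cite{QW} and Li--Qin \cite{LQ}. Convolution of top-dimensional cycles for a semismall map is a standard tool of Springer theory \cite{CG}. The technique of treating it without denominators for the Hilbert--Chow morphism, by separating and adding configurations of points, appears in the work of Braden and Mautner \cite{BM}. They show that the convolution algebra for $X=\C^2$, with coefficients in any field, is the character ring of $\fS_n$ tensored with that field. Finally, Voevodsky \cite{Voe} also constructs non-additive functors on motives, namely symmetric powers, by defining them first on finite correspondences.
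\end{remark}

\subsection{Outline of the paper}
Section~\ref{sec:bifinite} presents Chow correspondences between surfaces by bifinite cycles. Section~\ref{sec:incidence} collects the properties of the $\Gamma_\nu$. In Section~\ref{sec:cycle} we define the cycle $F_n(f)$ and check its compatibility with identities and composition, and in Section~\ref{sec:integral} we prove that it is integral. Theorems~\ref{thm:determined} and~\ref{thm:functor} are proved in Section~\ref{sec:functor}, and the two corollaries in Section~\ref{sec:applications}.

%%%%%%%%%%%%%%%%%%%
\section{Bifinite correspondences}\label{sec:bifinite}
%%%%%%%%%%%%%%%%%%%

From now on a \emph{surface} is a smooth quasi-projective $k$-scheme of pure dimension two. We will say when projectivity is assumed.

\subsection{Correspondences with supports}\label{sec:supports}
Write $\Cyc_d(S)$ for the group of $d$-cycles on a scheme $S$. We will use repeatedly that
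\begin{equation}\label{eq:rigid}
\CH_d(S)=\Cyc_d(S)\qquad\text{if }\dim S\le d.
\end{equation}
This group is free on the $d$-dimensional components of $S$. An equality in it can therefore be checked with rational coefficients, or after extending the ground field. The coefficient of a component can be read off after any \'etale pullback that covers its generic point.

We use the refined products of \cite[Chapter 8]{Ful}. Let $q\colon J\to U$ be a morphism with $U$ smooth, $\gamma$ a $d$-cycle on $J$, and $f$ a cycle of codimension $c$ supported on a closed set $Z\subset U$. Then there is a class $\gamma\cdot_qf\in\CH_{d-c}(q^{-1}Z)$. It is compatible with proper pushforward, flat pullback, Gysin maps and field extension.

In particular, let $V_1,V_2,V_3$ be smooth and equidimensional. Let $S\subset V_1\times V_2$ and $S'\subset V_2\times V_3$ be closed sets which are proper over each factor, and let $S'\circ S$ be the image of $S\times_{V_2}S'$ in $V_1\times V_3$. Composition of correspondences refines to an associative product
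\[\CH_b(S')\otimes\CH_a(S)\to\CH_{a+b-\dim V_2}(S'\circ S),\]
compatible with enlarging the supports; see \cite[Remark 16.1]{Ful} and \cite[\S4]{dCM}. All compositions in Sections~\ref{sec:incidence} and~\ref{sec:cycle} are meant in this sense.

\subsection{The moving lemma}
Let $X$ and $Y$ be projective surfaces.

\begin{definition}
For a smooth connected $k$-scheme $T$, let $B_T(X,Y)$ be the group of cycles of codimension two on $X\times Y\times T$ whose support is finite over $X\times T$ and over $Y\times T$. We call these cycles \emph{bifinite}, and we put $B(X,Y)=B_{\Spec k}(X,Y)$.
\end{definition}

If $Z$ and $Z'$ are finite over both factors, so is $Z'\circ Z$. By \eqref{eq:rigid}, the composition of two bifinite cycles is thus a well-defined bifinite cycle. For $h\in B_T(X,Y)$ and $t\in T(k)$, we denote by $h_t\in B(X,Y)$ the Gysin pullback to $t$.

\begin{proposition}\label{prop:moving}
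The following sequence is exact:
\[B_{\A^1}(X,Y)\xrightarrow{\;h\mapsto h_0-h_1\;}B(X,Y)\longrightarrow\CH_2(X\times Y)\longrightarrow0.\]
\end{proposition}

We deduce this from the moving lemma for cycles of bounded degree \cite[Theorem 3.1]{FL}, in the form given over an arbitrary field by Friedlander and Voevodsky (see also the exposition in \cite{Lev}).

\begin{theorem*}[{\cite[\S6]{FV}}]
Let $V\subset\PP^N_k$ be smooth, projective and equidimensional, and let $r,s,e\geq0$ be integers with $r+s\ge\dim V$. For smooth $T$, let $z^+(T)$ be the monoid of effective cycles on $V\times T$ which are equidimensional of relative dimension $r$ over $T$. There are monoid homomorphisms
\[H^+,H^-\colon z^+(T)\to z^+(T\times\A^1),\]
compatible with pullback in $T$, with the following properties for $c\in z^+(T)$.
\begin{enumerate}[label=(\roman*)]
\item The restriction of $H^+(c)-H^-(c)$ to $T\times\{0\}$ is $c$.
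\item Let $(t,u)$ be a $\bar k$-point of $T\times\A^1$ and $W$ an effective $s$-cycle on $V_{\bar k}$, with $\deg c_t\le e$ and $\deg W\le e$. If $u\ne0$, or if $c_t$ meets $W$ properly, then both cycles $H^\pm(c)_{(t,u)}$ meet $W$ properly.
\end{enumerate}
\end{theorem*}

\begin{proof}[Proof of Proposition~\ref{prop:moving}]
The sequence is clearly a complex. Apply the theorem to $V=X\times Y$ with $r=s=2$, and extend $H=H^+-H^-$ additively to all equidimensional cycles. The cycles $\{x\}\times Y$ and $X\times\{y\}$, for $\bar k$-points $x$ and $y$, have bounded degree, and we always take $e$ above this bound. An element of $z^+(T)$ is bifinite if and only if its fibers over $\bar k$-points of $T$ meet all of these cycles properly.

Let $c$ be a $2$-cycle on $V$, and take $e$ at least the degrees of its positive and negative parts. Then $H(c)_1$ is bifinite and rationally equivalent to $H(c)_0=c$. This proves surjectivity.

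Now let $f\in B(X,Y)$ be rationally equivalent to zero. Then $f=g_0-g_1$ for a $3$-cycle $g$ on $V\times\A^1$ whose components dominate $\A^1$. Take $e$ at least the degrees of the positive and negative parts of $f$, and of the fibers of the positive and negative parts of $g$. By (ii), the cycles $h=H(f)$ and $h'=H(g)|_{u=1}$ lie in $B_{\A^1}(X,Y)$. We have $h_0=f$ by (i), and $h_1=h'_0-h'_1$ by compatibility with pullback. Hence $f=(h+h')_0-(h+h')_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{The incidence correspondences}\label{sec:incidence}
%%%%%%%%%%%%%%%%%%%

The material in this section is essentially contained in \cite{dCM}. We give proofs because we need the statements with supports and in every characteristic.

\subsection{Definition}
Let $H_m\subset(\A^2)^{[m]}$ be the reduced subscheme of subschemes supported at the origin. It is defined over the prime field, so it is geometrically reduced. It is geometrically irreducible of dimension $m-1$, by Brian\c con \cite{Bri} in characteristic zero and by Premet \cite{Pre} in general. If $x_1,\dots,x_r$ are distinct geometric points of a surface $X$, the reduced fiber of $\rho$ over $\sum\nu_ix_i$ is $\prod H_{\nu_i}$. It has dimension $n-r$.

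Let $\nu=(\nu_1,\dots,\nu_\ell)$ be a composition of $n$, that is, a sequence of positive integers with sum $n$. Let $A_\nu\subset\fS_\ell$ be its stabilizer, and put
\[c_\nu=\prod_{i=1}^\ell(-1)^{\nu_i-1}\nu_i.\]
Consider the reduced closed subscheme
\[I_\nu=I_\nu(X)=\Bigl\{(x_1,\dots,x_\ell,\xi)\ \Bigm|\ \rho(\xi)=\sum\nu_ix_i\Bigr\}\subset X^\ell\times X^{[n]}.\]
It is proper over $X^\ell$ and finite over $X^{[n]}$. Let $I_\nu^\circ$ be the part lying over the open set $X^\ell_\circ$ of tuples of distinct points. It has pure dimension $n+\ell$, and its complement in $I_\nu$ has smaller dimension. We define
\[\Gamma_\nu=\Gamma^X_\nu\in\Cyc_{n+\ell}(I_\nu)\]
to be the cycle of the closure of $I^\circ_\nu$, viewed as a correspondence from $X^\ell$ to $X^{[n]}$.

\subsection{\'Etale maps}
Let $\phi\colon X'\to X$ be an \'etale map of surfaces. Let $X'^{[n]}_\phi\subset X'^{[n]}$ be the open set of subschemes on whose geometric support $\phi$ is injective. Such a subscheme maps isomorphically onto its image. This defines a morphism $\phi^{[n]}\colon X'^{[n]}_\phi\to X^{[n]}$, which is \'etale by the infinitesimal lifting criterion.

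\begin{lemma}\label{lem:etale}
The map induced by $\phi$ gives an isomorphism
\[I_\nu(X')|_{X'^{[n]}_\phi}\xrightarrow{\sim}I_\nu(X)\times_{X^{[n]}}X'^{[n]}_\phi,\]
under which $\Gamma^{X'}_\nu$ is the pullback of $\Gamma^X_\nu$. If $D\subset X'^\ell$ is the preimage of $X^\ell_\circ$, it also gives an isomorphism $I^\circ_\nu(X')|_D\cong I^\circ_\nu(X)\times_{X^\ell}D$.
\end{lemma}

\begin{proof}
The target of the first map is \'etale over $I_\nu(X)$, hence reduced. Each coordinate $x_i$ is therefore a section of the universal subscheme $\phi(\xi')$ over it. Since $\xi'\to\phi(\xi')$ is an isomorphism, $x_i$ lifts uniquely to a section of $\xi'$. These lifts define the inverse map. The isomorphism matches the loci of distinct points, so it matches the cycles. The second map is a morphism of \'etale $I^\circ_\nu(X)$-schemes which is bijective on geometric points.
\end{proof}

We have $I_{(m)}(\A^2)\cong\A^2\times H_m$ by translation. Applying the lemma to the fold map $X\sqcup\dots\sqcup X\to X$ and to \'etale coordinates, we see that $I_\nu^\circ\to X^\ell_\circ$ is Zariski locally trivial with fiber $\prod H_{\nu_i}$. In particular $I^\circ_\nu$ is geometrically reduced, so the formation of $\Gamma_\nu$ commutes with field extension.

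\subsection{Orthogonality}
For $w\in\fS_\ell$, write $[w]$ for the graph of its action on $X^\ell$.

\begin{proposition}\label{prop:orth}
Let $\mu,\nu$ be partitions of $n$. In the Chow group of $X^{\ell(\nu)}\times_{S^nX}X^{\ell(\mu)}$ we have
\[\tr{\Gamma}_\mu\circ\Gamma_\nu=\begin{cases}c_\nu\sum_{w\in A_\nu}[w]&\text{if }\mu=\nu,\\0&\text{otherwise.}\end{cases}\]
\end{proposition}

\begin{proof}
The class has dimension $\ell(\mu)+\ell(\nu)$, and its support is finite over both factors. By \eqref{eq:rigid} we may assume that $k$ is algebraically closed. The class vanishes unless $\ell(\mu)=\ell(\nu)=\ell$. In that case a component of dimension $2\ell$ meets $X^\ell_\circ\times X^\ell_\circ$. This forces $\mu=\nu$, and the component lies in the graph of some $w\in A_\nu$. Since $\Gamma_\nu\circ[w]=\Gamma_\nu$, it remains to compute the multiplicity along the diagonal.

Let $\delta$ be the diagonal embedding of $X^{[n]}$. Near the diagonal of $X^\ell_\circ$, our class is the pushforward along $I^\circ_\nu\to X^\ell_\circ$ of the restriction of $\delta^!(\Gamma_\nu\times\Gamma_\nu)$. By the two parts of Lemma~\ref{lem:etale}, this restriction and its pushforward are compatible with \'etale maps of surfaces. Using the fold map, we find that the multiplicity is the product of the multiplicities for the one-part partitions $(\nu_i)$. Using \'etale coordinates, we find that the multiplicity for $(m)$ is the same for all surfaces. For $X=\PP^2$ it is the intersection number
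\[\deg\bigl([H_m]\cdot\mathrm{pr}_*\Gamma_{(m)}\bigr)\quad\text{on }X^{[m]}.\]

In characteristic zero $I_{(m)}$ maps birationally onto its image in $X^{[m]}$, and this number is $(-1)^{m-1}m$ by the theorem of Ellingsrud and Str\o mme \cite{ES}.

For characteristic $p$, work over $\Z_{(p)}$. The special fiber of the closure of $H_{m,\Q}$ is supported on the irreducible variety $H_{m,\F_p}$. It has multiplicity one, because the closure contains as an open subset the affine space of ideals
\[(y-a_1x-\dots-a_{m-1}x^{m-1},\ x^m).\]
Thus $[H_m]$ specializes to $[H_m]$, and by translation $\Gamma_{(m)}$ specializes to $\Gamma_{(m)}$. Specialization commutes with proper pushforward and preserves intersection numbers \cite[\S20.3]{Ful}, so the value is the same.
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Defining the cycle $F_n(f)$}\label{sec:cycle}
%%%%%%%%%%%%%%%%%%%

The proof of integrality will involve shrinking and deforming cycles, so we work in somewhat greater generality than that of bifinite cycles. Fix a binomial ring $R$ and put $R_\Q=R\otimes\Q$.

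\subsection{Supports}
Let $X,Y$ be surfaces, $T$ a smooth connected $k$-scheme, and $U\subset X\times Y\times T$ an open subset. A closed subset $Z\subset U$ is \emph{admissible} if it is quasi-finite over $X\times T$ and over $Y\times T$.

Write $|\xi|$ for the geometric support of a subscheme $\xi$, and put
\[U^{[n]}=\{(\xi,\eta,t)\mid|\xi|\times|\eta|\times\{t\}\subset U\}\subset X^{[n]}\times Y^{[n]}\times T.\]
This is open, because the universal subschemes are finite over the Hilbert schemes. Let $\St_n(Z)\subset U^{[n]}$ be the set of $(\xi,\eta,t)$ for which one can write
\[\rho(\xi)=x_1+\dots+x_n,\qquad\rho(\eta)=y_1+\dots+y_n,\qquad(x_i,y_i,t)\in Z\text{ for all }i.\]
It is closed, because $X^n\to S^nX$ and $Y^n\to S^nY$ are finite. For example, $\St_n(\Delta_X)=X^{[n]}\times_{S^nX}X^{[n]}$.

\begin{lemma}\label{lem:dim}
Let $Z$ be admissible.
\begin{enumerate}
\item We have $\dim\St_n(Z)\le2n+\dim T$, and every component of this dimension dominates $T$.
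\item Let $T=\Spec k$, and let $(\xi,\eta)$ be a geometric generic point of a component of dimension $2n$. Then
\[\rho(\xi)=\sum_{i=1}^r\nu_ix_i,\qquad\rho(\eta)=\sum_{i=1}^r\nu_iy_i,\]
where the $x_i$ are distinct and the $y_i$ are distinct. Each $(x_i,y_i)$ lies over a generic point of $Z$, and each $(x_i,y_j)$ with $i\ne j$ lies over a generic point of $X\times Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the case of a point, applied to the fibers over $T$. So let $T=\Spec k$, and let $(\xi,\eta)$ be any geometric point of $\St_n(Z)$. Form the bipartite graph with vertex set $|\xi|\sqcup|\eta|$ in which $x$ and $y$ are joined when $(x,y)\in Z$. Let $r$ and $s$ be the sizes of $|\xi|$ and $|\eta|$, and let $c$ be the number of connected components. No vertex is isolated, so $c\le\min(r,s)$.

By admissibility, each of two adjacent vertices is algebraic over the other. The field generated by all the vertices therefore has transcendence degree at most $2c$ over $k$. Adding the dimensions of the two Hilbert--Chow fibers gives
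\[\operatorname{trdeg}_kk(\xi,\eta)\le2c+(n-r)+(n-s)\le2n.\]
If equality holds, then $c=r=s$, so the graph is a union of $r$ disjoint edges $(x_i,y_i)$. The multiplicities at the two ends of an edge agree by the definition of $\St_n(Z)$. Moreover the edges are algebraically independent, and each has transcendence degree two. This gives (2).
\end{proof}

\subsection{The definition}
Let $f$ be a cycle of codimension two on $U$ with coefficients in $R$, supported on an admissible set $Z$. For a composition $\nu$ of $n$ with $\ell$ parts, let $J_\nu$ be the preimage of $U^{[n]}$ in $I_\nu(X)\times I_\nu(Y)\times T$. There is a finite projection $\pi\colon J_\nu\to U^{[n]}$, and a map $q\colon J_\nu\to U^\ell$ whose $i$th component is $(x_i,y_i,t)$. Put
\[P_\nu(f)=\pi_*\bigl((\Gamma^X_\nu\times\Gamma^Y_\nu\times[T])|_{J_\nu}\cdot_qf^{\times\ell}\bigr).\]
This class has dimension $2(n+\ell)+\dim T-2\ell=2n+\dim T$ and is supported on $\St_n(Z)$. By Lemma~\ref{lem:dim} and \eqref{eq:rigid} it is a well-defined cycle. It does not depend on the order of the parts of $\nu$, or on the choice of $Z$.

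\begin{definition}\label{def:F}
We define $F_n(f)\in\Cyc_{2n+\dim T}(\St_n(Z))\otimes R_\Q$ by
\[F_n(f)=\sum_{\text{partitions }\nu}\frac{P_\nu(f)}{c_\nu\,|A_\nu|}=\sum_{\text{compositions }\nu}\frac{P_\nu(f)}{c_\nu\,\ell(\nu)!}.\]
\end{definition}

If $T=\Spec k$, $U=X\times Y$ and $Z$ is finite over both factors, then by construction
\begin{equation}\label{eq:P}
P_\nu(f)=\Gamma^Y_\nu\circ f^{\times\ell}\circ\tr{\Gamma}^X_\nu,
\end{equation}
and we recover \eqref{eq:intro}.

\begin{lemma}\label{lem:formal}
The cycle $F_n(f)$ has the following properties.
\begin{enumerate}
\item Its formation commutes with field extension, with shrinking $U$, and with passing to the generic fiber over $T$. For $t\in T(k)$, its Gysin pullback to $t$ is $F_n(f_t)$.
\item Let $T=\Spec k$, and let $\phi\colon X'\to X$ and $\psi\colon Y'\to Y$ be \'etale. The pullback of $F_n(f)$ by $\phi^{[n]}\times\psi^{[n]}$ agrees with $F_n((\phi\times\psi)^*f)$ over $X'^{[n]}_\phi\times Y'^{[n]}_\psi$.
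\item Let $f_i$ be a cycle with admissible support on $X_i\times Y_i$, for $i=1,2$. Let $f_1\sqcup f_2$ be their sum on $(X_1\sqcup X_2)\times(Y_1\sqcup Y_2)$. Under the decomposition $(X_1\sqcup X_2)^{[n]}=\coprod_{a+b=n}X_1^{[a]}\times X_2^{[b]}$ and its analogue for $Y_1\sqcup Y_2$,
\[F_n(f_1\sqcup f_2)=\sum_{a+b=n}F_a(f_1)\times F_b(f_2).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for each $P_\nu$ by the compatibilities recalled in Section~\ref{sec:supports}. So does (2): by Lemma~\ref{lem:etale}, the scheme $J_\nu$ and its cycle for $(X',Y')$ are obtained from those for $(X,Y)$ by base change along $\phi^{[n]}\times\psi^{[n]}$, compatibly with the maps $q$.

For (3), expand $(f_1\sqcup f_2)^{\times\ell}$ as a sum over the subsets $E\subset\{1,\dots,\ell\}$ of positions where $f_1$ occurs. Let $\nu_E$ and $\nu_{E^c}$ be the corresponding subsequences of $\nu$. Over $X_1^E\times X_2^{E^c}$ we have $\Gamma_\nu=\Gamma_{\nu_E}\times\Gamma_{\nu_{E^c}}$, and likewise for $Y$. Hence
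\[P_\nu(f_1\sqcup f_2)=\sum_EP_{\nu_E}(f_1)\times P_{\nu_{E^c}}(f_2).\]
We have $c_\nu=c_{\nu_E}c_{\nu_{E^c}}$, and a given pair of compositions of lengths $i$ and $j$ arises from exactly $\binom{i+j}{i}$ pairs $(\nu,E)$. The second formula of Definition~\ref{def:F} now gives the result.
\end{proof}

\subsection{Checking functoriality I: identities}

\begin{proposition}\label{prop:identity}
For every surface $X$ we have $F_n(\Delta_X)=\Delta_{X^{[n]}}$ as cycles.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:formal} we may assume that $k$ is algebraically closed and $X$ is connected. Composition makes $\Cyc_{2n}(\St_n(\Delta_X))\otimes\Q$ into an algebra with unit $\Delta_{X^{[n]}}$. The set $\St_n(\Delta_X)$ is the union, over the partitions $\nu$ of $n$, of the images of the irreducible varieties $I^\circ_\nu\times_{X^{\ell(\nu)}}I_\nu^\circ$. So the dimension of the algebra is at most the number of partitions of $n$.

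Put $e_\nu=(c_\nu|A_\nu|)^{-1}\,\Gamma_\nu\circ\tr{\Gamma}_\nu$. By Proposition~\ref{prop:orth} these are orthogonal idempotents. They are nonzero, since $e_\nu\circ\Gamma_\nu=\Gamma_\nu$ is a nonzero top-dimensional cycle on $I_\nu$. They therefore form a basis of the algebra, and their sum $F_n(\Delta_X)$ is its unit.
\end{proof}

\begin{example}
In the notation of this proof, $F_n(m\Delta_X)=\sum_\nu m^{\ell(\nu)}e_\nu$. The function $\nu\mapsto m^{\ell(\nu)}$ is the character of $\fS_n$ on $(\C^m)^{\otimes n}$. For $n=2$ we get
\[F_2(m\Delta_X)=m^2\Delta_{X^{[2]}}+\binom m2P_{(2)}(\Delta_X),\]
which shows why binomial rings appear.
\end{example}

\subsection{Checking functoriality II: composition}

\begin{proposition}\label{prop:composition}
Let $X,Y,W$ be projective surfaces. Let $f\in B(X,Y)\otimes R$ and $g\in B(Y,W)\otimes R$ have supports $Z$ and $Z'$. Then
\[F_n(g)\circ F_n(f)=F_n(g\circ f)\qquad\text{in }\Cyc_{2n}(\St_n(Z'\circ Z))\otimes R_\Q.\]
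\end{proposition}

\begin{proof}
We have $\St_n(Z')\circ\St_n(Z)\subset\St_n(Z'\circ Z)$, so both sides lie in the stated group. Let $\nu$ be a partition of $n$ with $\ell$ parts. The correspondence $g^{\times\ell}$ commutes with permutations of the factors, so \eqref{eq:P} and Proposition~\ref{prop:orth} give
\begin{equation}\label{eq:intertwine}
F_n(g)\circ\Gamma^Y_\nu=\frac1{|A_\nu|}\sum_{w\in A_\nu}\Gamma^W_\nu\circ g^{\times\ell}\circ[w]=\Gamma_\nu^W\circ g^{\times\ell}
\end{equation}
in $\CH_*(\St_n(Z')\circ I_\nu(Y))\otimes R_\Q$. Composing on the right with $f^{\times\ell}\circ\tr{\Gamma}^X_\nu$, we get $F_n(g)\circ P_\nu(f)=P_\nu(g\circ f)$ with support in $\St_n(Z'\circ Z)$. Now divide by $c_\nu|A_\nu|$ and sum over $\nu$.
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Proof of integrality}\label{sec:integral}
%%%%%%%%%%%%%%%%%%%

\begin{theorem}\label{thm:integral}
Let $U\subset X\times Y\times T$ be open, and let $f$ be a cycle of codimension two on $U$, with admissible support and with coefficients in a binomial ring $R$. Then $F_n(f)$ has coefficients in $R$.
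\end{theorem}

By Lemmas~\ref{lem:dim}(1) and~\ref{lem:formal}(1), the coefficients of $F_n(f)$ are the same as those obtained from the generic fiber of $f$ over $T$. Since the ground field is arbitrary, we may replace it by $k(T)$. For the rest of this section we therefore let $U$ be an open subset of $X\times Y$.

\subsection{Generically \'etale cycles}

\begin{lemma}\label{lem:good}
Let $Z\subset U$ be admissible, reduced and of pure dimension two. Suppose that a dense open subset $X'\subset Z$ is \'etale over both $X$ and $Y$. Then every coefficient of $F_n([Z])$ is $0$ or $1$.
\end{lemma}

\begin{proof}
The scheme $X'$ is a surface. Let $\phi\colon X'\to X$ and $\psi\colon X'\to Y$ be the projections, and put $U'=(\phi\times\psi)^{-1}(U)\subset X'\times X'$. The open subscheme $(\phi\times\psi)^{-1}(X')$ of $(\phi\times\psi)^{-1}(Z)$ is smooth of pure dimension two. It contains the diagonal $\Delta_{X'}$, which is thus open as well as closed in it. So
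\[(\phi\times\psi)^{-1}(Z)=\Delta_{X'}\sqcup Z'\]
as schemes, with $Z'$ closed in $U'$.

Let $(\xi,\eta)$ be a geometric generic point of a $2n$-dimensional component of $\St_n(Z)$, and use the notation of Lemma~\ref{lem:dim}(2). The points $z_i=(x_i,y_i)$ lie in $X'$. As $\phi$ and $\psi$ are \'etale, $\xi$ and $\eta$ lift to subschemes $\xi'\in X'^{[n]}_\phi$ and $\eta'\in X'^{[n]}_\psi$, both with support $\{z_1,\dots,z_r\}$. No pair $(z_i,z_j)$ lies in $Z'$. Indeed, for $i=j$ it lies on the diagonal, and for $i\ne j$ its image $(x_i,y_j)$ is not in $Z$. Hence
\[(\xi',\eta')\in(U'\smallsetminus Z')^{[n]}.\]

On $U'\smallsetminus Z'$ the cycle $(\phi\times\psi)^*[Z]$ is $\Delta_{X'}$. By Lemma~\ref{lem:formal}, the \'etale pullback of $F_n([Z])$ therefore agrees near $(\xi',\eta')$ with $F_n(\Delta_{X'})$. By Proposition~\ref{prop:identity} this is the reduced cycle $\Delta_{X'^{[n]}}$. So the coefficient of our component is $0$ or $1$.
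\end{proof}

\subsection{Effective cycles}

\begin{lemma}\label{lem:effective}
If $f$ is an effective integral $2$-cycle on $U$ with admissible support, then $F_n(f)$ has integer coefficients.
\end{lemma}

\begin{proof}
Write $f=\sum m_i[Z_i]$ with $m_i>0$, and let $\zeta_i$ be the generic point of $Z_i$. By Lemma~\ref{lem:dim}(2), no component of $F_n(f)$ is lost if we replace $U$ by a dense open subset containing all the $\zeta_i$. We shrink $U$ freely in this way.

We first arrange that $f$ is the cycle of a complete intersection. We may assume that $U$ is affine and that the $Z_i$ are disjoint, with ideals $\fp_i$. The local ring at $\zeta_i$ is regular of dimension two, so its maximal ideal is generated by two elements $a_i,b_i\in\fp_i$. By the Chinese remainder theorem there are $a,b\in\cO(U)$ with
\[a\equiv a_i^{m_i},\qquad b\equiv b_i\pmod{\fp_i^{m_i+1}}\]
for all $i$, and with $a=b=1$ on the components of $U$ that contain no $\zeta_i$. By Nakayama's lemma $(a,b)=(a_i^{m_i},b_i)$ at $\zeta_i$, and this ideal has colength $m_i$. After shrinking $U$ again, keeping it affine, the scheme $V(a,b)$ has no other components. Its cycle is then $f$.

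Next we perturb the equations. Let $u_0=1$, and let $u_1,\dots,u_d$ generate the $k$-algebra $\cO(U)$. Let $T=\A^{2d+2}$, with coordinates $s_0,\dots,s_d,t_0,\dots,t_d$, and put
\[\cZ=V\Bigl(a+\sum_js_ju_j,\ b+\sum_jt_ju_j\Bigr)\subset U\times T.\]
Solving for $s_0$ and $t_0$ shows that $\cZ\cong U\times\A^{2d}$. At any geometric point of $U$, the parameters can be chosen so that the two equations vanish and have arbitrarily prescribed differentials along $U$. So the open subset of $\cZ$ where it is \'etale over both $X\times T$ and $Y\times T$ meets every fiber of $\cZ\to U$. This subset is therefore dense.

Let $\cU\subset U\times T$ be the complement of the closed subset of $\cZ$ where one of these two projections fails to be quasi-finite. Then $\cU$ contains $U\times\{0\}$, and $h=[\cZ\cap\cU]$ has admissible support. The generic fiber of $\cZ\cap\cU$ over $T$ satisfies the hypotheses of Lemma~\ref{lem:good} over the field $k(T)$. Hence $F_n(h)$ has integer coefficients.

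Finally, $a,b$ is a regular sequence, so $h_0=[V(a,b)]=f$. By Lemma~\ref{lem:formal}(1), $F_n(f)$ is the Gysin pullback of the integral cycle $F_n(h)$ to $0\in T$. This pullback lies in $\CH_{2n}(\St_n(\bigcup Z_i))$, which by \eqref{eq:rigid} is a group of integral cycles.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Let $Z_1,\dots,Z_s$ be the components of $f$. By Definition~\ref{def:F}, the coefficient of a given component in $F_n(\sum m_i[Z_i])$ is a polynomial in $m_1,\dots,m_s$ with rational coefficients. This polynomial has degree at most $n$ and is independent of $R$. By Lemma~\ref{lem:effective} it takes integer values on $\Z_{\ge0}^s$. Taking finite differences at the origin, we see that it is an integer combination of products $\binom{m_1}{j_1}\cdots\binom{m_s}{j_s}$. It therefore maps $R^s$ to $R$.
\end{proof}

%%%%%%%%%%%%%%%%%%%
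\section{The functors on motives}\label{sec:functor}
%%%%%%%%%%%%%%%%%%%

All surfaces are now projective.

\subsection{Passing to rational equivalence}

\begin{proposition}\label{prop:descends}
Let $R$ be binomial. For $f\in B(X,Y)\otimes R$, the class of $F_n(f)$ in $\CH_{2n}(X^{[n]}\times Y^{[n]})\otimes R$ depends only on the class of $f$ in $\CH_2(X\times Y)\otimes R$.
\end{proposition}

\begin{proof}
The sequence of Proposition~\ref{prop:moving} stays exact after tensoring with $R$. So if $f$ and $f'$ have the same class, then $f-f'=h_0-h_1$ for some $h\in B_{\A^1}(X,Y)\otimes R$. After adding the constant family $(f-h_0)\times\A^1$, we may assume that $h_0=f$ and $h_1=f'$.

By Theorem~\ref{thm:integral}, $F_n(h)$ is a cycle on $X^{[n]}\times Y^{[n]}\times\A^1$ with coefficients in $R$. By Lemma~\ref{lem:formal}(1), its fibers at $0$ and $1$ equal $F_n(f)$ and $F_n(f')$ as cycles with coefficients in $R_\Q$. Since $R\subset R_\Q$, the same equalities hold with coefficients in $R$.
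\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functor}]
By Propositions~\ref{prop:moving} and~\ref{prop:descends} we have maps
\[F_n\colon\Hom(M(X)_R,M(Y)_R)\to\Hom(M(X^{[n]})_R,M(Y^{[n]})_R).\]
They preserve identities by Proposition~\ref{prop:identity}. In Proposition~\ref{prop:composition}, both sides come from $\Cyc_{2n}(\St_n(Z'\circ Z))\otimes R$, by Theorem~\ref{thm:integral} and \eqref{eq:rigid}. This group is torsion-free, so they are equal in it. Hence the maps $F_n$ preserve composition. We obtain a functor on $\Surf(k,R)$ by setting
\[F_n(X,e)=(X^{[n]},F_n(e)).\]

Properties (1) and (3) are clear from Definition~\ref{def:F} and Lemma~\ref{lem:formal}(1). Since $(X,e)\oplus(X',e')=(X\sqcup X',e\sqcup e')$, property (2) is Lemma~\ref{lem:formal}(3). For $R=\Q$, Propositions~\ref{prop:orth} and~\ref{prop:identity} say that the $\Gamma_\nu$ give the isomorphism in (4) when $M=M(X)_\Q$. It is natural by \eqref{eq:intertwine}, so it passes to direct summands.
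\end{proof}

\subsection{Isomorphisms and finite coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:determined}]
Functors preserve isomorphisms. So for a binomial ring, and in particular for $\Z$, the statement follows from Theorem~\ref{thm:functor}.

For $\Z/m$, let $n\ge1$. We claim that integral correspondences $f,d\in\CH_2(X\times Y)$ satisfy
\begin{equation}\label{eq:congruence}
F_n(f+m^nd)\equiv F_n(f)\pmod m.
\end{equation}
Choose bifinite representatives. By Theorem~\ref{thm:integral}, the function $t\mapsto F_n(f+td)$ on $\Z$ is a polynomial of degree at most $n$ with values in integral cycles. Thus
\[F_n(f+td)=F_n(f)+\sum_{j=1}^n\binom tjD_j\]
for some integral cycles $D_j$. For $1\le j\le n$ and any prime $p$ we have $v_p(j)\le n-1$. The identity $j\binom tj=t\binom{t-1}{j-1}$ then shows that $m$ divides $\binom{m^n}j$, which proves \eqref{eq:congruence}.

Now let $f$ be an integral correspondence which is an isomorphism modulo $m$. It is also an isomorphism modulo $m^n$, because an endomorphism of the form $1+m\epsilon$ is invertible modulo $m^n$. Let $g$ be an integral correspondence inverse to $f$ modulo $m^n$. By functoriality and \eqref{eq:congruence}, $F_n(g)$ is inverse to $F_n(f)$ modulo $m$.
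\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Lefschetz summands and torsion summands}\label{sec:applications}
%%%%%%%%%%%%%%%%%%%

In this section the coefficients are $\Z$ unless stated otherwise.

\subsection{The product formula}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
For $i=0,1,2$, the motive $\LL^i$ is a summand of $M(\PP^2)$. Hence $F_n(\LL^i)$ is a summand of $M((\PP^2)^{[n]})$, which is a sum of powers of $\LL$ by \cite[Theorem 4.1]{Tot}. Such sums form a category equivalent to that of graded free abelian groups of finite rank. So $F_n(\LL^i)$ is again such a sum, and its multiplicities can be computed rationally. Theorem~\ref{thm:functor}(4) gives
\[F_n(\LL^i)\cong\bigoplus_{\nu\vdash n}\LL^{n+(i-1)\ell(\nu)},\]
whose generating series is $\prod_{j\geq1}(1-\LL^{i+j-1}q^j)^{-1}$. Now apply Theorem~\ref{thm:functor}(2).
\end{proof}

\subsection{Bounding torsion}

\begin{theorem}\label{thm:torsion}
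Let $f$ be a morphism in $\Surf(k,\Z)$ which is killed by an integer $N\ge1$. For $n\ge1$, the morphism $F_n(f)$ is killed by $N\prod_{p\mid N}p^{v_p(n)}$.
\end{theorem}

The proof uses a version of Newton's identities. Let $\sigma_X\in B(X\sqcup X,X)$ be the graph of the fold map. The components of $F_n(\sigma_X)$ are integral correspondences $m^X_{a,b}$ from $X^{[a]}\times X^{[b]}$ to $X^{[n]}$, for $a+b=n$.

\begin{lemma}\label{lem:newton}
For $f\in\CH_2(X\times Y)$, the following holds in $\CH_{2n}(X^{[n]}\times Y^{[n]})$:
\[nF_n(f)=\sum_{j=1}^n(-1)^{j-1}\,m^Y_{j,n-j}\circ\Bigl(\bigl(\Gamma^Y_{(j)}\circ f\circ\tr{\Gamma}^X_{(j)}\bigr)\times F_{n-j}(f)\Bigr)\circ\tr{m}^X_{j,n-j}.\]
\end{lemma}

\begin{proof}
Represent $f$ by a bifinite cycle with support $Z$. Both sides refine to elements of $\Cyc_{2n}(\St_n(Z))$, so we may compute with rational coefficients.

By permuting factors, \eqref{eq:intertwine} holds for all compositions. Apply it to $g=\sigma_X$ and $\nu=(j,\beta)$, where $\beta$ is a composition of $n-j$. Restrict to the locus where the first point lies in the first copy of $X$ and the others lie in the second. This gives $m_{j,n-j}\circ(\Gamma_{(j)}\times\Gamma_\beta)=\Gamma_{(j,\beta)}$, and hence
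\[m^Y_{j,n-j}\circ\bigl(P_{(j)}(f)\times P_\beta(f)\bigr)\circ\tr{m}^X_{j,n-j}=P_{(j,\beta)}(f).\]
On the other hand, $n=\sum\nu_i$, and $P_\nu$ and $c_\nu$ are symmetric in the parts of $\nu$. Summing over compositions, we get
\[nF_n(f)=\sum_\nu\frac{\nu_1P_\nu(f)}{c_\nu\,(\ell(\nu)-1)!}=\sum_{j=1}^n(-1)^{j-1}\sum_\beta\frac{P_{(j,\beta)}(f)}{c_\beta\,\ell(\beta)!}.\]
The lemma follows from these two formulas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Each term on the right of Lemma~\ref{lem:newton} is killed by $N$, so $nN$ kills $F_n(f)$. Moreover $f$ vanishes with coefficients in $\Z[1/N]$. By Theorem~\ref{thm:functor}(3), with these coefficients $F_n(f)=F_n(0)=0$. So a power of $N$ also kills $F_n(f)$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Gorchinskiy and Orlov show that
\[M(X)\cong\one\oplus\LL^{\oplus r}\oplus\LL^2\oplus M',\]
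where the identity of $M'$ is killed by $N$ \cite[Proposition 2.2 and the proof of Proposition 2.3]{GO}. By Corollary~\ref{cor:product}, $M(X^{[n]})$ is a sum of powers of $\LL$ and of motives $F_b(M')\otimes\LL^i$ with $1\le b\le n$. Theorem~\ref{thm:torsion}, applied to the identity of $M'$, gives the first statement.

An Enriques surface has $N=2$, and it satisfies $\CH_0(X)=\Z$ by \cite{BKL}. The decomposition persists over any extension $K$, and the Chow groups of powers of $\LL$ are torsion-free. This gives the last statement.
\end{proof}

\end{document}
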